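# A NONLINEAR STABILITY CRITERION FOR THE PLASMA-VACUUM INTERFACE PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study static equilibria of an ideal compressible plasma separated by vacuum from a perfectly conducting wall. No symmetry is imposed. We assume that the plasma magnetic field has no zeros and is not collinear with the vacuum field on the interface.

Suppose that the energy functional $\delta W$ of Bernstein, Frieman, Kruskal and Kulsrud is nonnegative and that the plasma field has no hyperbolic closed line. Then smooth perturbations of size $\delta$ stay small for times much longer than $\log(1/\delta)$, and for a power of $1/\delta$ if the magnetic surfaces are nested. Conversely, suppose that $\delta W$ takes a negative value or that a hyperbolic closed field line lies inside the plasma. Then perturbations of size $\delta$ in $C^\infty$ reach order one in a fixed $C^r$ norm within a time $O(\log(1/\delta))$. The proof combines a tame estimate with arbitrarily small growth rate, a Nash-Moser iteration on long time intervals, and a construction of singular Alfvén waves.

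## 1. Introduction

The motion of an ideal compressible plasma is described by the system
$$\begin{cases}\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \rho(\partial_t+v\cdot\nabla)v-(H\cdot\nabla)H+\nabla q=0,\\ \partial_tH=\nabla\times(v\times H),\qquad \operatorname{div}H=0,\qquad(\partial_t+v\cdot\nabla)S=0\end{cases}\tag{1}$$
for the density $\rho$, velocity $v$, magnetic field $H$ and entropy $S$. The pressure $p(\rho,S)$ is a smooth function, and $q=p+\frac12|H|^2$. The plasma fills a region $\Omega^+(t)$ inside a fixed vessel $\Omega$, with $\rho>0$ and $p_\rho>0$ up to its boundary $\Gamma(t)$. In the remaining region $\Omega^-(t)$ the vacuum fields satisfy
$$\nabla\times\mathcal H=0,\qquad\operatorname{div}\mathcal H=0,\qquad\nabla\times E=-\partial_t\mathcal H.\tag{2}$$
The interface $\Gamma(t)$ is carried by $v$. Let $n$ be the unit normal, pointing out of the plasma on $\Gamma(t)$, and let $[q]=q-\frac12|\mathcal H|^2$. The boundary conditions are
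$$\begin{aligned}&[q]=0,\quad H\cdot n=\mathcal H\cdot n=0,\quad n\times(E+v\times\mathcal H)=0&&\text{on }\Gamma(t),\\&\mathcal H\cdot n=0,\quad n\times E=0&&\text{on }\partial\Omega.\end{aligned}\tag{3}$$

Secchi and Trakhinin [17] proved local well-posedness of the interface problem under the condition
$$|H\times\mathcal H|>0\quad\text{on the interface},\tag{4}$$
introduced in [22]. They worked in a slab driven by a surface current, and postponed the isolated system with a multiply connected vacuum region. That system is the one used for confinement; in fact (4) forces each component of a closed interface to be a torus. For later local results see [23], the survey [18] and, in the incompressible case, [21, 13].

The question behind this model is which equilibria are stable. By an *equilibrium* we mean a smooth time-independent solution with $v=0$ whose pressure is constant on each component of the interface $\Gamma$. It satisfies $j\times H=\nabla p$, where $j=\nabla\times H$. The classical test is the energy principle of Bernstein, Frieman, Kruskal and Kulsrud [1]. For a smooth displacement $\xi$, put $\xi_n=\xi\cdot n$, $H'=\nabla\times(\xi\times H)$ and
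$$\delta W(\xi)=\int_{\Omega^+}\big(\rho p_\rho(\operatorname{div}\xi)^2+|H'|^2+(\xi\cdot\nabla p)\operatorname{div}\xi+H'\cdot(j\times\xi)\big)-\int_\Gamma[\partial_nq]\,\xi_n^2+\int_{\Omega^-}|\mathcal H'|^2.\tag{5}$$
Here $[\partial_nq]=\partial_nq-\frac12\partial_n|\mathcal H|^2$, and $\mathcal H'$ is the curl-free field such that
$$\int_{\Omega^-}\mathcal H'\cdot\mathfrak k=\int_\Gamma\xi_n\,\mathcal H\cdot\mathfrak k\quad\text{for all curl-free }\mathfrak k.\tag{6}$$
The linearized equations have solutions growing exponentially in $L^2$ exactly when $\delta W$ takes a negative value [1, 10].

The nonlinear results known to us concern special configurations. Conditional stability theorems based on conserved quantities are collected in [7]. Hwang [8] proved nonlinear instability for gravity-driven steady states. The linear instability of the $z$-pinch is treated in [3], and Bian [2] passed from an unstable eigenvalue to nonlinear instability for analytic cylindrical columns.

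In this paper we find the nonlinear criterion for three-dimensional equilibria satisfying (4). It consists of the energy principle and one further condition, on the field lines.

1.1. **The reference domain.** Let $\Omega$ be a smooth bounded domain in $\mathbb R^3$ or in $\mathbb R^2\times(\mathbb R/L\mathbb Z)$. Let $\Omega^+\Subset\Omega$ have smooth boundary $\Gamma$, and put $\Omega^-=\Omega\setminus\overline{\Omega^+}$.

A *reference state* consists of $\rho_0>0$, $S_0$, $H_0$ in $\Omega^+$ and $\mathcal H_0$ in $\Omega^-$, all smooth up to the boundary. Both fields are divergence-free and tangent to the boundary, $\mathcal H_0$ is curl-free, and (4) holds. The reference state is an equilibrium only when we say so. We write $B=H_0$ and $\partial_B=B\cdot\nabla$.

1.2. **A formulation in the fixed domain.** We use the Lagrangian description of [14]. Let $\eta=\mathrm{id}+u(t,\cdot)$ be the position of the particles, and let $J=\det\nabla\eta$. Then
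$$\rho\circ\eta=\rho_0/J,\qquad S\circ\eta=S_0,\qquad H\circ\eta=\partial_B\eta/J.\tag{7}$$
Extend $u$ across $\Gamma$ by Seeley's reflection operator, cut off near $\Gamma$, and let $\Phi$ be the resulting extension of $\eta$. Put
$$\mathcal K=\{\mathfrak k\in L^2(\Omega^-):\nabla\times\mathfrak k=0\},\quad\mathfrak h=(\nabla\Phi)^T\mathcal H\circ\Phi,\quad A=(\det\nabla\Phi)(\nabla\Phi)^{-1}(\nabla\Phi)^{-T}.$$
Faraday's law and the conditions on $E$ in (3) say that $\partial_t(A\mathfrak h)$ is the curl of a field with zero tangential trace. Equivalently, it is orthogonal to $\mathcal K$. So the vacuum field with the fluxes of $\mathcal H_0$ is given by the Lax-Milgram problem
$$\mathfrak h\in\mathcal K,\qquad\int_{\Omega^-}A\mathfrak h\cdot\mathfrak k=\int_{\Omega^-}\mathcal H_0\cdot\mathfrak k\quad\forall\,\mathfrak k\in\mathcal K.\tag{8}$$
With (7) and (8), problem (1)–(3) becomes $\mathbb F(u)=0$, where $\mathbb F=(\mathbb P,\mathbb B)$ and
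$$\mathbb P(u)=\rho_0\partial_t^2u+J\big(\nabla q-(H\cdot\nabla)H\big)\circ\eta,\qquad\mathbb B(u)=[q]\circ\eta|_\Gamma.\tag{9}$$

We always require $u$ to be *admissible*, that is, $\|u(t)\|_{C^2}<\epsilon_0$. Here $\epsilon_0$ is so small that $\Phi$ is a diffeomorphism and, by Schauder estimates for (8), condition (4) holds uniformly. We write $\mathbf u=(u,\partial_tu)$.

The equation $\mathbb P(u)=0$ determines the Taylor series of $u$ at $t=0$ from $\mathbf u(0)$. Smooth data are *compatible* if $\mathbb B$ vanishes to infinite order on this series. For example, at an equilibrium all admissible data supported away from $\Gamma$ are compatible.

## 2. Function spaces

2.1. **Weighted and anisotropic norms.** For functions on $(-\infty,T]\times\Omega^\pm$ and $\gamma\ge0$, let $|u|$ be the supremum norm and
$$\|u\|^2=\int_{-\infty}^Te^{2\gamma(T-t)}\|u(t)\|_{L^2}^2\,dt.$$
Fix finitely many smooth vector fields $Z_i$ that generate all fields tangent to $\Gamma$ and $\partial\Omega$. We assign the weights
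$$\operatorname{wt}\partial_t=\tfrac18,\qquad\operatorname{wt}Z_i=\tfrac14,\qquad\operatorname{wt}\partial_{x_j}=1.$$
A *monomial* $Y$ is a product of these operators, and its weight is the sum of their weights. The weights differ from those of the spaces $H^m_*$ in [17]. They are chosen so that almost all commutators below are of lower order.

For $s\in\mathbb N$, let $\|u\|_s$ be the sum of $\|Yu\|$ over $Y=\partial_t^j$, $Z^\alpha$, $\partial_x^\beta$ of weight at most $s$. Define $|u|_s$ in the same way. In $\|u\|_{s,tan}$, and for functions on $\Gamma$, the derivatives $\partial_x^\beta$ are omitted.

2.2. **Calculus inequalities.** The next lemma is proved in Appendix A. Its constants do not depend on $\gamma$ or $T$.

**Lemma 1.** *There are smoothing operators $S_\theta$, $\theta\ge1$, which preserve vanishing for $t<t_0$ and satisfy*
$$\|S_\theta u\|_r\le C\theta^{r-s}\|u\|_s\ \ (r>s),\qquad\|u-S_\theta u\|_r\le C\theta^{r-s}\|u\|_s\ \ (r<s).\tag{10}$$
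*If $r<s$, $0<\vartheta<1$ and $\operatorname{wt}Y\le(1-\vartheta)r+\vartheta s$, then*
$$\|Yu\|\le C\|u\|_r^{1-\vartheta}\|u\|_s^\vartheta.\tag{11}$$
*Inequality (11) also holds for the norms built on $L^\infty$ and $L^\infty_tL^2_x$. For monomials in $\partial_t,Z_i$, it holds for the tangential norms, including those built on $L^2(\Gamma)$ and $H^{1/2}(\Gamma)$.*

The Moser inequalities for products and compositions follow as usual, and $|u|_s\le C\|u\|_{s+3}$.

A *lower order term* at level $s$ is a product $Y_1c\cdots Y_lc\cdot YU$ with $\operatorname{wt}Y\le s-\frac18$ and total weight at most $s+1$. If $|c|_2\le C$, then for $0<\nu\le1$
$$\|Y_1c\cdots Y_lc\cdot YU\|\le\nu\|U\|_s+C\nu^{-8s}(1+|c|_{s+2})\|U\|.\tag{12}$$
Indeed, (11) bounds $|Y_ic|$ by $C(1+|c|_{s+2})^{(\operatorname{wt}Y_i-1)_+/s}$. These exponents add up to at most $\vartheta=1-\operatorname{wt}Y/s$. Since $\|YU\|\le C\|U\|^\vartheta\|U\|_s^{1-\vartheta}$, Young's inequality gives (12).

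## 3. Main result and discussion

An *X-line* is a closed line of $H_0$ whose Poincaré map has no multiplier of modulus one. We say that $H_0$ has *nested magnetic surfaces* if $H_0\cdot\nabla\psi=0$ for some $\psi\in C^\infty(\overline{\Omega^+})$ whose critical set consists of finitely many closed field lines in $\Omega^+$, on which the transversal Hessian of $\psi$ is definite.

**Theorem 2.** *Let the reference state be an equilibrium satisfying (4), with $H_0\ne0$ in $\overline{\Omega^+}$.*

*(a) Assume that $\delta W\ge0$ and that $\overline{\Omega^+}$ contains no X-line. For every $m$ there is $l$ with the following property. Given $\Theta>0$, for all sufficiently small $\delta$, all compatible data with $\|\mathbf u(0)\|_{C^l}\le\delta$ generate a smooth solution satisfying*
$$\|\mathbf u(t)\|_{C^m}\le\delta^{1/2}\qquad\text{for }0\le t\le\Theta\log(1/\delta).$$
*If $H_0$ has nested magnetic surfaces, this holds for $0\le t\le\delta^{-\kappa}$, with some $\kappa=\kappa(m)>0$.*

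*(b) Assume that $\delta W(\xi)<0$ for some $\xi$, or that $\Omega^+$ contains an X-line. Then there are $\epsilon,\Theta>0$, numbers $\delta_n\to0$ and smooth solutions $u_n$ on $[0,T_n]$ such that*
$$\|\mathbf u_n(0)\|_{C^l}\le C_l\delta_n\ \text{ for every }l,\qquad T_n\le\Theta\log(1/\delta_n),\qquad\|\mathbf u_n(T_n)\|_{C^{r_*}}\ge\epsilon.$$
*The integer $r_*$ is an absolute constant.*

The conclusions of (a) and (b) exclude each other. We therefore obtain the following criterion.

**Corollary 3.** *Assume in addition that no X-line lies on $\Gamma$, as is the case if $\nabla p\ne0$ on $\Gamma$. Then the equilibrium is stable in the sense of (a) if and only if $\delta W\ge0$ and the plasma contains no X-line.*

The proof also gives local well-posedness for the isolated system.

**Theorem 4.** *For any reference state, compatible data with $\|u(0)\|_{C^2}<\epsilon_0/2$ generate a unique smooth solution of $\mathbb F(u)=0$ on some interval $[0,T]$. If the reference state is an equilibrium, there is $\epsilon_*>0$ such that $T\ge1$ whenever $\|\mathbf u(0)\|_{C^{r_*}}\le\epsilon_*$.*

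**Remark 5.** The condition on X-lines does not follow from $\delta W\ge0$. Let $x_3$ be periodic and $\psi=\log|(x_1+ix_2)^2-1|$. For nonzero $c_0<c_1<c_2<c_3$ with $c_2>0$, take
$$\Omega=\{c_0<\psi<c_3\},\quad\Omega^+=\{c_1<\psi<c_2\},\quad H_0=\nabla^\perp\psi+e_3,\quad\mathcal H_0=\nabla^\perp\psi+2e_3,\quad p=\tfrac32.$$
This is an equilibrium satisfying (4). Since $j=0$ and $[\partial_nq]=0$, the functional (5) is a sum of squares. If $c_1>0$, the surfaces are nested and (a) applies. If $c_1<0$, the plasma contains the X-line $x_1=x_2=0$ and (b) applies.

Part (a) is not a statement about all times, and part (b) measures growth in $C^{r_*}$, not in $L^2$. The perturbations are those of the energy principle: the plasma is displaced with mass, entropy and magnetic fluxes frozen in, and is given an initial velocity. We do not treat magnetic nulls, or X-lines on the interface.

It is known in physics that exponential separation of field lines steepens Alfvén waves [19], and hyperbolic stagnation points play a similar role for the Euler equations [6]. Short-wave arguments of that kind give growth from data of higher and higher frequency. Part (b) needs growth from one fixed smooth perturbation. We obtain it by testing against a singular wave carried by the stable manifold of the X-line.

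The paper is organized as follows. In Sections 4 and 5 we write the linearized problem as a wave equation with a symmetric form and prove its energy estimate. In Section 6 we prove the tame estimate. Its growth rate can be made arbitrarily small because we commute the equation with operators averaged along the field lines. Sections 7 and 8 contain the iteration scheme and the proofs of Theorems 4 and 2(a). Sections 9 and 10 prove Theorem 2(b). The appendices deal with the function spaces and the flow of $H_0$.

## 4. The linearized problem

4.1. **Basic state.** Throughout, $d$ is an absolute integer, which we increase finitely many times. A *basic state* is a smooth admissible $u$ on $(-\infty,T]$ with all $|u|_s$ finite and $|u|_d\le K_0$. It need not satisfy any equation. Constants $C$ may depend on $K_0$ and $s$. A *coefficient* is a function $c$ determined by $u$ such that $|c|_2\le C$ and $|c|_s\le C(1+|u|_{s+d})$ for all $s$.

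**Lemma 6.** *Smooth functions of $x$ and of a bounded number of derivatives of $u,\Phi,\mathfrak h$ are coefficients. They differ from their values at $u=0$ by $O(|u|_d)$ in the norm $|\cdot|_2$. Moreover,*
$$\|\mathbb F'(u)z\|_s\le C\big(\|z\|_{s+d}+|u|_{s+d}\|z\|_d\big),\qquad\|\mathbb F''(u)(z,z)\|_s\le C(|u|_{s+d})\|z\|^2_{s+d}.\tag{13}$$

*Proof.* The local terms are covered by the Moser inequalities. The extension operator is bounded in each of our norms.

The field $\mathfrak h$ and its derivatives with respect to $u$ solve problems of the form $h\in\mathcal K$, $\int Ah\cdot\mathfrak k=\int F\cdot\mathfrak k$. The pull-back of one-forms by the flow of a tangent field preserves $\mathcal K$, and turns this problem into the same one with transformed $A,F$. Differentiating in the flow parameters and in $t$, and using the Lax-Milgram bound inductively, we get
$$\|Yh(t)\|_{L^2}\le C\sum|Y_1A|\cdots|Y_lA|\,\|Y_0F(t)\|_{L^2}$$
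for $Y=\partial_t^j$ or $Z^\alpha$, where the total weight on the right is at most $\operatorname{wt}Y$. Elliptic regularity gives the same bound for $Y=\partial_x^\beta$. Now apply (11), and the trace and Sobolev inequalities. $\square$

4.2. **Linearized equations.** Let $z=\xi\circ\eta$ be a variation of $u$. By (7), the variation of $H\circ\eta$ is $b_\xi\circ\eta$, where $b_\xi=(H\cdot\nabla)\xi-H\operatorname{div}\xi$. The Eulerian variation of $q$ is
$$q'=-\rho p_\rho\operatorname{div}\xi+H\cdot b_\xi-\xi\cdot\nabla q.$$
Since $J((H\cdot\nabla)H)\circ\eta=\partial_B(H\circ\eta)$, we find
$$\mathbb P'(u)z=\rho_0\partial_t^2z+J\big(\nabla q'+\nabla^2q\,\xi+\nabla q\operatorname{div}\xi-(H\cdot\nabla)b_\xi\big)\circ\eta.$$
By (8), the Eulerian variation $\mathcal H'$ is curl-free, and $\mathcal H'-\nabla\times(\xi\times\mathcal H)$ is orthogonal to curl-free fields. This is (6) in the displaced domain. If $\xi_\tau$ is the tangential part of $\xi$, then
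$$\mathbb B'(u)z=\mathbb B_e'(u)z+(\xi_\tau\cdot\nabla[q])\circ\eta,\qquad\mathbb B_e'(u)z=\big(q'-\mathcal H\cdot\mathcal H'+[\partial_nq]\xi_n\big)\circ\eta.\tag{14}$$
The term with $\xi_\tau$ is a product of $z$ and $\nabla_\Gamma\mathbb B(u)$, and will be a quadratic error. We study the effective operator $\mathbb F'_e=(\mathbb P',\mathbb B_e')$.

4.3. **An equivalent weak formulation.** Multiply the spatial part of $\mathbb P'(u)z$ by a test field $\tilde\xi\circ\eta$ and integrate by parts. This gives the boundary integral of $q'\tilde\xi_n$, plus the symmetric bilinear form associated with $\int\mathcal Q(\xi,\operatorname{div}\xi)$, where
$$\mathcal Q(\xi,y)=\rho p_\rho y^2+|(H\cdot\nabla)\xi-Hy|^2+2y\,\xi\cdot\nabla q+\nabla^2q(\xi,\xi).\tag{15}$$

Put $z=\Pi w$ with $\Pi=J^{-1}\nabla\eta$, and transform the test field in the same way. By the Piola identity, $(\operatorname{div}\xi)\circ\eta=J^{-1}\operatorname{div}w$, and $\xi_n\,dS$ pulls back to $w_n\,dS$. Set
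$$Dw=(w,\partial_Bw,\operatorname{div}w),\qquad\|w\|_V^2=\|Dw\|_{L^2}^2+\|w_n\|^2_{H^{1/2}(\Gamma)},$$
and let $V\subset L^2$ be the completion of the smooth fields in this norm. This space does not depend on $u$.

For smooth $z$, the equation $\mathbb F_e'(u)z=(\hat f,g)$ is equivalent to
$$(M_0w_{tt}+M_1w_t+M_2w,\zeta)+a(t;w,\zeta)=(f,\zeta)+\langle G,\zeta\rangle\quad\forall\,\zeta\in V.\tag{16}$$
Here $(\cdot,\cdot)$ is the product of $L^2(\Omega^+)$, $f=\Pi^T\hat f$, $\langle G,\zeta\rangle=-\int_\Gamma g\zeta_n$, and
$$M_0=\rho_0\Pi^T\Pi,\qquad M_1=2\rho_0\Pi^T\Pi_t,\qquad M_2=\rho_0\Pi^T\Pi_{tt}.$$
The form $a$ is symmetric:
$$a(t;w,\zeta)=(QDw,D\zeta)+\langle\mathcal Nw_n,\zeta_n\rangle,\qquad\langle\mathcal N\varphi,\varphi'\rangle=\int_\Gamma\beta\varphi\varphi'+\int_{\Omega^-}Ah_\varphi\cdot h_{\varphi'}.\tag{17}$$
The field $h_\varphi\in\mathcal K$ solves $\int Ah_\varphi\cdot\mathfrak k=\int_\Gamma\varphi\,b\cdot\mathfrak k$, where $b=(\nabla\Phi)^{-1}\mathcal H\circ\Phi$. The functions $M_i,Q,\beta,A,b$ are coefficients. By (15), the block of $Q$ acting on $(\partial_Bw,\operatorname{div}w)$ is positive definite. By (4), $B$ and $b$ span the tangent planes of $\Gamma$.

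Curl-free fields have tangential traces in $H^{-1/2}$, so $\mathcal N:H^{1/2}\to H^{-1/2}$ is bounded. Conjugation by the flow of a tangent field only changes $A,b,\beta$ and the surface measure. Hence, as in Lemma 6, the iterated commutators of $\mathcal N$ with $\partial_t$ and with smooth tangent fields are bounded from $H^{1/2}$ to $H^{-1/2}$. Their norms are at most $C\sum|Y_1c|\cdots|Y_lc|$, where the total weight does not exceed that of the fields commuted. The constant is polynomial in finitely many $C^j$ norms of these fields. Thus $\mathcal N$ can be treated as a coefficient in Leibniz' rule and in (12).

At an equilibrium, for any smooth field $\xi$ and any function $y$,
$$\int_{\Omega^+}\mathcal Q(\xi,y)=\int_{\Omega^+}\Big(\rho p_\rho y^2+\big|[H,\xi]-Hy\big|^2+2y\,\xi\cdot\nabla p+[H,\xi]\cdot(j\times\xi)\Big),\tag{18}$$
where $[H,\xi]=(H\cdot\nabla)\xi-(\xi\cdot\nabla)H$. To check this, let $N\xi=(\xi\cdot\nabla)H$. From $\nabla q=(H\cdot\nabla)H$ we get $\nabla^2q=N^2+(H\cdot\nabla)N$. Integrate the last term by parts and use $(N-N^T)\xi=j\times\xi$. Taking $y=\operatorname{div}\xi$ in (18) shows that $a(\xi,\xi)=\delta W(\xi)$ when $u=0$.

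## 5. The basic energy estimate

**Lemma 7.** *For every basic state,*
$$c\|w\|_V^2\le a(t;w,w)+C\|w\|_{L^2}^2.\tag{19}$$

*Proof.* Let $\varphi=w_n$. The field $\nabla\times(w\times B)$ is divergence-free, is bounded in $L^2$ by $C\|Dw\|_{L^2}$, and has normal trace $\operatorname{div}_\Gamma(B\varphi)$. So $\varphi$ and $\operatorname{div}_\Gamma(B\varphi)$ are bounded in $H^{-1/2}$ by $C\|Dw\|_{L^2}$. Testing the equation for $h_\varphi$ with gradients bounds $\operatorname{div}_\Gamma(b\varphi)$ in $H^{-1/2}$ by $C\|h_\varphi\|_{L^2}$. Since $B$ and $b$ span the tangent planes,
$$\|\varphi\|_{H^{1/2}}\le C(\|Dw\|_{L^2}+\|h_\varphi\|_{L^2}).$$
This proves (19) apart from the term with $\beta$. Let $\tilde\varphi$ be an $H^1$ extension of $\varphi$, and let $\chi$ be a cut-off equal to $1$ on $\Gamma$. Since $H^1\subset L^6$, choosing the support of $\chi$ thin gives
$$\|\varphi\|^2_{L^2(\Gamma)}=\int_{\Omega^+}\operatorname{div}(\chi\tilde\varphi w)\le\nu\|w\|_V^2+C_\nu\|w\|^2_{L^2}$$
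for any $\nu>0$. $\square$

Let $U=(w_t,Dw,w_n)$, where the last component is always measured in $H^{1/2}(\Gamma)$. Let $\sigma$ bound $|\partial_tM_0|$, $|M_1|$, $|M_2|$ and the norm of the form $\partial_ta$ on $V$. By Lemma 6 we may take $\sigma\le C|u|_d$.

**Lemma 8.** *Let $0<\lambda<\gamma$, with $\lambda$ in a bounded set. Assume that $a(t;w,w)\ge-\lambda^2(M_0w,w)$ and $\sigma\le c\lambda^2(\gamma-\lambda)$, where $c$ is a small constant. Then smooth solutions of (16) vanishing in the past, together with the data, satisfy*
$$(\gamma-\lambda)\|U\|+(\gamma-\lambda)^{1/2}\|U(T)\|_{L^2}\le C\lambda^{-2}\big(\|f\|+\|\partial_tG\|_{V'}\big),\tag{20}$$
*where the last norm is the weighted $L^2$ norm in time with values in $V'$.*

*Proof.* Let $\mathcal I=(M_0w_t,w_t)+a(t;w,w)+2\lambda^2(M_0w,w)$. Then $\mathcal I\ge(M_0w_t,w_t)+\lambda^2(M_0w,w)$. It follows that $4\lambda^2(M_0w,w_t)\le2\lambda\mathcal I$ and, by (19), that $C\mathcal I\ge\lambda^2\|U(t)\|^2_{L^2}$. Taking $\zeta=w_t$ in (16) gives
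$$\mathcal I'\le(2\lambda+C\sigma\lambda^{-2})\mathcal I+2(f,w_t)+2\langle G,w_t\rangle.$$
Multiply by $e^{2\gamma(T-t)}$, integrate in $t$, and integrate the last term by parts. We have $\|G(T)\|_{V'}^2+2\gamma\|G\|^2_{V'}\le2\|G\|_{V'}\|\partial_tG\|_{V'}$, so
$$\lambda^2\big(\|U(T)\|_{L^2}^2+(\gamma-\lambda)\|U\|^2\big)\le C\big(\|f\|+\|\partial_tG\|_{V'}\big)\big(\|U\|+\gamma^{-1/2}\|U(T)\|_{L^2}\big).$$
This implies (20). $\square$

The proof uses no property of the form beyond its symmetry, (19) and the stated bounds. It therefore applies also to the two variants of (16) introduced in the next section.

## 6. The tame estimate in anisotropic Sobolev spaces

Let $\phi_\tau$ be the flow of $B$ in $\overline{\Omega^+}$. In Appendix B we show that, if $B$ has no zeros and no X-lines, then
$$\|\phi_\tau\|_{C^j}\le C_{j,\varepsilon}e^{\varepsilon|\tau|}\quad\text{for all }j\text{ and }\varepsilon>0.\tag{21}$$
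For nested magnetic surfaces these norms grow at most polynomially in $|\tau|$.

**Theorem 9.** *Let $u$ be a basic state, and let $F=(\hat f,g)$ be smooth and vanish for $t<t_0$. Then $\mathbb F_e'(u)z=F$ has a unique smooth solution vanishing for $t<t_0$. The estimate*
$$\|z\|_s\le K_s\big(\|F\|_{s+d}+|u|_{s+d}\|F\|_d\big)\tag{22}$$
*holds, with $K_s$ independent of $u$, $t_0$ and $T$, in each of the following cases.*

*(A) $\gamma$ is sufficiently large, depending on $s$ and $K_0$.*

*(B) The hypotheses of Theorem 2(a) hold, $\gamma\in(0,1]$ is arbitrary, and $|u|_d\le1/K_s$.*

*In case (B), with nested magnetic surfaces, $K_s$ is bounded by a polynomial in $1/\gamma$.*

We prove both cases together, for $s\ge1$. In case (A) we fix $\lambda$ by (19) and put $\varepsilon=1$. In case (B) we put $\lambda=\gamma/2$ and $\varepsilon=c_s\gamma^3$, with $c_s$ small, and we assume $|u|_d\le\varepsilon$. Then $\delta W\ge0$ and Lemma 6 give $a(t;w,w)\ge-C\varepsilon\|w\|_V^2$. With (19), this yields $a(t;w,w)\ge-C\varepsilon\|w\|^2_{L^2}$.

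In both cases Lemma 8 applies, and
$$\|U\|\le K_*\big(\|f\|+\|\partial_tG\|_{V'}\big),\qquad\sigma\le C\varepsilon,\tag{23}$$
where $K_*=C/\gamma$ in case (A) and $K_*=C\gamma^{-3}$ in case (B). Thus *$\varepsilon K_*$ is as small as we wish*.

In this section $C$ is independent of $\gamma$ and $\varepsilon$. Constants $K$ may depend on them, and do so polynomially in the nested case. We denote by $\mathcal E$ any quantity that is bounded, for all $\nu\in(0,1]$, by
$$\nu\|U\|_s+K\nu^{-8s}\Big(\|f\|_s+\|g\|_{s+1}+(1+|u|_{s+d})(\|f\|+\|g\|_1)\Big).$$
Note that $K\mathcal E$ is again of this form. By (12) and (23), so are the norms of lower order terms. It suffices to prove $\|U\|_s\le\mathcal E$ and then take $\nu=\frac12$.

6.1. **A conormal operator that almost commutes with $\partial_B$.** The construction imitates the adapted metrics of smooth dynamics. Write $\|v\|_{(j)}=\sum_{|\alpha|\le j}\|Z^\alpha v\|_{L^2(\Omega^+)}$. In case (A) let $P=\sum Z_i^2$. In case (B) let
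$$P=\sum_i\int_{\mathbb R}e^{-\varepsilon|\tau|}X_{i,\tau}^2\,d\tau,\qquad X_{i,\tau}=\phi_\tau^*Z_i.$$
The fields $X_{i,\tau}$ are tangent to $\Gamma$. By (21), the coefficients of $P$ are bounded by $K$ in each $C^j$.

**Lemma 10.** *The conormal operators $\mathcal P=P^{2s}$ and $R=[\partial_B,\mathcal P]$, of order $4s$, satisfy*
$$\|v\|_{(4s)}\le K\big(\|\mathcal Pv\|_{L^2}+\|v\|_{(4s-1)}\big),\qquad\|Rv\|_{L^2}\le C\varepsilon\|\mathcal Pv\|_{L^2}+K\|v\|_{(4s-1)}.\tag{24}$$

*Proof.* For tangent fields $X,X'$, integration by parts produces no boundary terms and gives
$$(X^2v,X'^2v)=\|XX'v\|^2_{L^2}+O(\|v\|_{(2)}\|v\|_{(1)}).$$
In case (B), therefore,
$$\|Pv\|^2_{L^2}=\sum_{i,i'}\iint e^{-\varepsilon|\tau|-\varepsilon|\tau'|}\|X_{i,\tau}X_{i',\tau'}v\|^2_{L^2}\,d\tau\,d\tau'+O\big(K\|v\|_{(2)}\|v\|_{(1)}\big).$$
Keeping only $|\tau|,|\tau'|\le1$ gives $\|v\|_{(2)}\le C\|Pv\|_{L^2}+K\|v\|_{(1)}$. Since $[\partial_B,X_{i,\tau}]=\partial_\tau X_{i,\tau}$,
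$$[\partial_B,P]=\varepsilon\sum_i\int\operatorname{sgn}(\tau)\,e^{-\varepsilon|\tau|}X_{i,\tau}^2\,d\tau.$$
Expanding its square in the same way gives $\|[\partial_B,P]v\|_{L^2}\le2\varepsilon\|Pv\|_{L^2}+K\|v\|_{(1)}$. In case (A) the first inequality is proved likewise, and it implies the second with $C$ in place of $2\varepsilon$.

Now iterate the first inequality, and note that $R-2s[\partial_B,P]P^{2s-1}$ has order $4s-1$. $\square$

The restriction of $P$ to $\Gamma$ is elliptic, uniformly in $\varepsilon$. Hence the first inequality in (24) also holds with norms built on $H^{1/2}(\Gamma)$.

6.2. **Tangential regularity.** We first add $\varsigma^2(\nabla w,\nabla\zeta)$ to $a$, where $0<\varsigma\le1$, and append $\varsigma\nabla w$ to $Dw$. The form is then coercive on $H^1$ modulo $L^2$. The problem has a solution whose time derivatives all lie in $H^1$ [12, Ch. 3]. This solution is smooth. Indeed, difference quotients along the flows of the $Z_i$ give conormal regularity, and the interior equation is now elliptic in space. The following estimates are uniform in $\varsigma$. In this subsection $\mathcal E$ is defined with $\|U\|_{s,tan}$.

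Differentiate (16) $8s$ times in $t$ and apply (23). The only commutators that are not of lower order are those in which exactly one derivative falls on $M_0$ or $a$. They contribute at most $CK_*\sigma\|\partial_t^{8s}U\|$, which is absorbed. Hence $\|\partial_t^{8s}U\|\le\mathcal E$.

For the conormal derivatives we use the Lie derivative of vector densities,
$$L_Xw=(X\cdot\nabla)w-(w\cdot\nabla)X+w\operatorname{div}X.$$
For tangent $X$ it satisfies $\operatorname{div}L_Xw=\operatorname{div}(X\operatorname{div}w)$ and $(L_Xw)_n=\operatorname{div}_\Gamma(Xw_n)$. Let $\mathbf P$ be obtained from $\mathcal P$ by replacing each field $X$ with $L_X$. Then
$$D\mathbf Pw=\mathcal PDw+\iota Rw+L'Dw,\qquad(\mathbf Pw)_n=\mathcal Pw_n+L''w_n.\tag{25}$$
Here $\iota$ inserts a vector into the slot of $\partial_Bw$, and $L',L''$ are conormal operators of order $4s-1$.

Use $\mathbf P\zeta$ as a test field in (16). Apply (25) to $\zeta$, integrate by parts, and apply (25) to $w$. The operators $\mathcal P$ and $R$ are symmetric up to order $4s-1$. We find that $\tilde w=\mathbf Pw$ solves (16) with
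$$\tilde f=\mathbf P^*f-\iota^TQ\,RDw+\dots,\qquad\langle\tilde G,\zeta\rangle=\langle G,\mathbf P\zeta\rangle+(Q\iota Rw,D\zeta)+\dots.$$
The omitted terms in $\tilde f$ and $\partial_t\tilde G$, including those with $\mathcal N$, contain at most $4s-1$ conormal derivatives and one time derivative of $U$. Their weight is at most $s-\frac18$, so they are of lower order. By (23) and (24), the vector $\tilde U$ associated with $\tilde w$ satisfies
$$\|\tilde U\|\le C\varepsilon K_*\|\mathcal PU\|+\mathcal E.$$
On the other hand, $\|\mathcal Pw\|\le\|\tilde w\|+\mathcal E$. So (24) and (25) give $\|\mathcal PU\|\le C\|\tilde U\|+\mathcal E$. Hence $\|\mathcal PU\|\le\mathcal E$, and
$$\|U\|_{s,tan}\le\mathcal E.\tag{26}$$

Case (A) is available for every $s$. Letting $\varsigma\to0$, we obtain a solution of (16) that satisfies (26) and for which all derivatives $\partial_t^jZ^\alpha U$ lie in $L^2$.

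6.3. **The system for the tangential components.** Near each component of $\Gamma$ take coordinates $(x_1,x_2,x_3)$, where $x_1$ is the distance to $\Gamma$ and $x_2,x_3$ are angles on the torus. Write $w=w^1\partial_1+w'$, with $w'=w^2\partial_2+w^3\partial_3$. Put $D^\flat w=(w,\partial_Bw)$. Completing the square in $\operatorname{div}w$ gives
$$QDw\cdot D\zeta=Q^\flat D^\flat w\cdot D^\flat\zeta+\pi\,(\operatorname{div}\zeta+\ell\cdot D^\flat\zeta),\qquad\pi=Q_{77}(\operatorname{div}w+\ell\cdot D^\flat w).\tag{27}$$
Here $Q_{77}>0$, and the block of $Q^\flat$ acting on $\partial_Bw$ is positive definite. The interior equation reads
$$M_0w_{tt}+M_1w_t+M_2w+D^{\flat*}(Q^\flat D^\flat w+\ell\pi)-\nabla\pi=f.\tag{28}$$

Let $U^I=(\pi,w^1,\partial_tw^1,\partial_Bw^1)$ be the noncharacteristic part of the solution. Equation (28) gives $\partial_1\pi$. The formula for $\operatorname{div}w$ gives $\partial_1w^1$, and we may apply $\partial_t$ or $\partial_B$ to it. Thus
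$$\partial_1U^I=cf+\sum_{\operatorname{wt}Y\le1/4}c\,YU,\tag{29}$$
with various coefficients $c$. Testing (28) with fields $\zeta'$ such that $\zeta^1=0$, we get
$$(M_0w'_{tt}+M_1w_t'+M_2w',\zeta')+a^\flat(t;w',\zeta')=(f',\zeta'),\qquad f'=f+\sum_{\operatorname{wt}Y\le1/4}c\,YU^I,\tag{30}$$
where $a^\flat(t;w',\zeta')=(Q^\flat D^\flat w',D^\flat\zeta')$. This form satisfies (19) with the norm $\|D^\flat w'\|_{L^2}$.

For $(w',w_t',\partial_Bw')$, equation (30) is a symmetric hyperbolic system whose only spatial derivative is $\partial_B$. Its boundary matrix vanishes, so it needs no boundary condition. For such a system, if the source has $k$ normal derivatives with all tangential derivatives in $L^2$, then so does the solution. To see this, cut off near $\Gamma$, shift the source in $x_1$ to make it smooth, solve the Cauchy problem after extension across $\Gamma$, and pass to the limit in the usual energy estimates. By (29), $f'$ has one more normal derivative than $U$. By induction on $k$, the solution $w$ is smooth. Uniqueness follows from (23).

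In case (B) we also need a lower bound for $a^\flat$. Since $p$ is locally constant on $\Gamma$ and $H\ne0$, the current $j$ is tangent to $\Gamma$. For $\xi=w'$, the first components of $\xi$, $j$ and $[H,\xi]$ are therefore $0$, $O(x_1)$ and $O(x_1)|\xi|$. Also $\xi\cdot\nabla p=O(x_1)|\xi|$. Apply (18) with $y=-\ell\cdot D^\flat w'$, and then use Lemma 6 and the analogue of (19). We obtain
$$a^\flat(t;w',w')\ge-C\varepsilon\|w'\|^2_{L^2}\quad\text{if }\operatorname{supp}w'\subset\{x_1\le\varepsilon\}.$$
So, in both cases, (23) holds for solutions of (30) supported in a thin collar.

6.4. **Normal derivatives.** In case (A) put $\omega_0=0$. In case (B) define on $\Gamma$
$$\omega_0=-\frac1{\tau_0}\int_0^{\tau_0}\log\partial_1\phi^1_\tau\,d\tau.$$
On $\Gamma$ we have $\partial_\tau\log\partial_1\phi_\tau^1=(\partial_1B^1)\circ\phi_\tau$, and hence
$$\partial_B\omega_0-\partial_1B^1=-\tau_0^{-1}\log\partial_1\phi^1_{\tau_0}.$$
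By (21), this has modulus at most $\varepsilon$ for large $\tau_0$. In the nested case $\tau_0=C\varepsilon^{-2}$ suffices, and $e^{\pm\omega_0}$ and their derivatives are polynomially bounded.

Extend $\omega_0$ independently of $x_1$. Let $\chi(x_1)$ be a cut-off equal to $1$ near $0$ and supported in a collar of width $1/K\le\varepsilon$. Put $\mathcal P_1=\chi e^{s\omega_0}\partial_1^s$. If the collar is thin enough, then
$$[\partial_B,\mathcal P_1]=s(\partial_B\omega_0-\partial_1B^1)\mathcal P_1+\dots=O(\varepsilon)\mathcal P_1+\dots.\tag{31}$$
The omitted terms have weight at most $s-\frac34$, because $\partial_1$ is conormal on the support of $\chi'$.

Apply $\mathcal P_1$ to the components of (30). By (29), the terms of $\mathcal P_1U^I$ and $\mathcal P_1f'$ that involve $U$ have weight at most $s-\frac12$. So both quantities are bounded by $\mathcal E$. Commutators with coefficients are of lower order. By (31), $\tilde w=\mathcal P_1w'$ solves (30) with sources $\tilde f,\tilde G$ such that
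$$\|\tilde f\|+\|\partial_t\tilde G\|\le C\varepsilon\|\mathcal P_1U\|+\mathcal E.$$
Here $\tilde G$ is measured in the norm dual to $\|D^\flat\cdot\|_{L^2}$, and $\mathcal P_1$ acts on the interior components of $U$.

By (27), $\operatorname{div}w$ is a combination of $\pi$ and $D^\flat w$. Therefore
$$\|\mathcal P_1U\|\le C\|(\tilde w_t,D^\flat\tilde w)\|+\mathcal E\le C\varepsilon K_*\|\mathcal P_1U\|+\mathcal E,$$
and $\|\mathcal P_1U\|\le\mathcal E$. Every derivative $\partial_x^\beta U$ with $|\beta|\le s$ is a multiple of $\mathcal P_1U$, with a factor bounded by $K$, plus lower order terms. With (26), we get $\|U\|_s\le\mathcal E$. Since $z=\Pi w$, the Moser inequalities give (22). This proves Theorem 9. $\square$

## 7. The iteration scheme

We use the fast scheme of [15], with an approximate inverse as in [24]. We include the proof because we need to know how the result depends on the constants.

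Let $u^a$ be a basic state with $\|u^a(t)\|_{C^2}\le\epsilon_0/2$. Let $F^a$ be smooth, equal to $\mathbb F(u^a)$ for $t<t_0$, and with zero boundary component for $t>t_0$. For smooth $z$ vanishing for $t<t_0$, put
$$\mathcal F(z)=\mathbb F(u^a+z)-F^a,\qquad v=-\mathbb F_e'(u^a+z)^{-1}\mathcal F(z).$$
By (13), (14) and (22), there are constants $K,K_s\ge1$, with $K_s$ increasing in $s$, such that for $\|z\|_d,\|v'\|_d\le1/K$
$$\begin{aligned}\|\mathcal F(z)\|_s&\le K_s(1+\|z\|_{s+d}),\\ \|v\|_s&\le K_s\big(\|\mathcal F(z)\|_{s+d}+\|z\|_{s+d}\|\mathcal F(z)\|_d\big),\\ \|\mathcal F(z+v')\|_0&\le K\big(\|v'-v\|_d+\|v'\|_d^2+\|v\|_d^2+\|\mathcal F(z)\|_d^2\big).\end{aligned}\tag{32}$$
These constants are polynomial in those of (22), in $|u^a|_{s+d}$ and in $\|\mathcal F(0)\|_s$. They are finite for every $s$ and every $\gamma\ge0$, by case (A), because all weights are equivalent on $[t_0,T]$.

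**Lemma 11.** *For every $m\ge2d$ there are $r$ and $N$, depending only on $m$ and $d$, with the following property. If $e:=\|\mathcal F(0)\|_0\le(CKK_r)^{-N}$, then $\mathcal F(z)=0$ has a smooth solution with $\|z\|_m\le e^{3/4}$.*

*Proof.* We may assume $e>0$. Put
$$\theta_0=1/e,\qquad\theta_{n+1}=\theta_n^{3/2},\qquad z_0=0,\qquad z_{n+1}=z_n+S_{\theta_n}v_n,$$
where $v_n$ corresponds to $z_n$. Let $K'$ denote fixed powers of $CKK_r$. For large $N$ they are at most $\theta_0^{1/10}$. We prove by induction that
$$\|z_n\|_m\le\sum_{i<n}\theta_i^{-4/5}\le e^{3/4},\qquad\|\mathcal F(z_n)\|_0\le\theta_n^{-1},\qquad1+\|z_n\|_r\le\theta_n^{5d}.$$

By (32), $\|\mathcal F(z_n)\|_{r-d}\le K'\theta_n^{5d}$. For large $r$, interpolation gives $\|\mathcal F(z_n)\|_d\le K'\theta_n^{-19/20}$. Then $\|v_n\|_0\le K'\theta_n^{-19/20}$ and $\|v_n\|_{r-2d}\le K'\theta_n^{5d}$. A second interpolation gives $\|v_n\|_{m+1}\le K'\theta_n^{-9/10}$. This proves the first bound for $n+1$.

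The second bound follows from (10) and (32), which give
$$\|\mathcal F(z_{n+1})\|_0\le K'(\theta_n^{8d-r}+\theta_n^{-9/5}).$$
Finally, for every $s\ge2d$,
$$1+\|z_{n+1}\|_s\le CK_s^2\,\theta_n^{2d}(1+\|z_n\|_s).$$
For $s=r$ this gives the third bound, since $7d<\frac32\cdot5d$. For any other $s$ it gives $\|z_n\|_s=O(\theta_n^{5d})$ as $n\to\infty$. Hence $\|v_n\|_s=O(\theta_n^{5d})$ for all $s$. Interpolating with the bound for $\|v_n\|_0$, we see that $z_n$ converges in every norm. $\square$

## 8. Proof of existence, uniqueness and stability

8.1. **An approximate solution.** Given compatible data, Borel's lemma provides a smooth $u^a$, supported in $|t|\le1$, with the Taylor series determined by the data and with $\|u^a(t)\|_{C^2}\le\epsilon_0/2$. Then $\mathbb F(u^a)$ is flat at $t=0$. We take $t_0=0$, $F^a=\mathbb F(u^a)$ for $t<0$, and $F^a=0$ for $t>0$. A zero of $\mathcal F$ gives a solution $u=u^a+z$ of the initial value problem.

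Suppose that the reference state is an equilibrium and $\|\mathbf u(0)\|_{C^l}\le\delta$, with $\delta$ small. Since $\mathbb F(0)=0$, any given finite number of Taylor coefficients are $O(\delta)$ in a given $C^j$ norm, provided that $l$ is large. The other terms in Borel's series can be cut off so that they contribute at most $\delta$. Thus, for each $r$, there is $l=l(r)$ such that
$$|u^a|_{r+d}\le C\delta,\qquad\|\mathcal F(0)\|_r\le C\delta e^{\gamma T}.\tag{33}$$

8.2. **Proof of Theorem 4.** Take $\gamma=0$ and $T\le1$. By case (A), the constants in (32) are uniform in $T$. Since $\|\mathcal F(0)\|_0\to0$ as $T\to0$, Lemma 11 gives a solution for small $T$. Near an equilibrium, (33) and Lemma 11 give a solution for $T=1$, with $r_*=l(r)$. We may increase $r_*$, and we take $r_*\ge21$.

Let $u$ and $u+z$ be two solutions with the same data. Then $z$ is flat at $t=0$. We extend $z$ by zero and $u$ smoothly to $t<0$. Since $\mathbb B(u)=0$ for $t>0$,
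$$\mathbb F_e'(u)z=-\int_0^1(1-\tau)\,\mathbb F''(u+\tau z)(z,z)\,d\tau.$$
By (22), (13) and (11), $\|z\|_0\le C\|z\|_{2d}^2\le C\|z\|_0^{3/2}$, uniformly for small $T$. Hence $z=0$ for small $T$, and uniqueness follows by continuation. The same proof applies with a given source in the interior equation. $\square$

8.3. **Proof of Theorem 2(a).** Apply Lemma 11 with the index $\max(m+4,2d)$. Use case (B) of Theorem 9 for $s\le r$, and use (33). We find a constant $K(\gamma)$, independent of $T$, such that
$$\delta e^{\gamma T}\le1/K(\gamma)\quad\Longrightarrow\quad u\text{ exists on }[0,T]\text{ and }\|\mathbf u(t)\|_{C^m}\le C(\delta e^{\gamma T})^{3/4}.$$
The integer $l$ does not depend on $\gamma$. For $T=\Theta\log(1/\delta)$ choose $\gamma=\min(1,1/(4\Theta))$. Then $\delta e^{\gamma T}\le\delta^{3/4}$, and the claim follows for small $\delta$. In the nested case $K(\gamma)\le C\gamma^{-N'}$ for some $N'$, and we choose $\gamma=1/T=\delta^\kappa$ with $\kappa<1/N'$. $\square$

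## 9. Linear growth near an X-line

From now on the reference state is an equilibrium, and we drop the index $0$. Let $\mathscr X$ be the Fréchet space of smooth fields $f$ supported in $[-\frac34,-\frac14]\times\overline{\Omega^+}$. For $f\in\mathscr X$, let $\xi$ be the solution of $\mathbb F'(0)\xi=(f,0)$ that vanishes in the past, and put $\boldsymbol\xi=(\xi,\partial_t\xi)$. By case (A) of Theorem 9, $\xi$ is smooth, and for each $j$ there is $l$ with
$$\|\boldsymbol\xi(t)\|_{C^j}\le Ce^{Ct}\|f\|_{C^l}.\tag{34}$$

**Theorem 12.** *If $\Omega^+$ contains an X-line, there are $\mu>0$ and $f\in\mathscr X$ such that $e^{-\mu t}\|\boldsymbol\xi(t)\|_{C^3}$ is unbounded as $t\to+\infty$.*

9.1. **Coordinates.** Let $\mathcal D=\rho^{-1/2}H\cdot\nabla$ be the derivative along the Alfvén velocity. The Poincaré map preserves magnetic flux, so its multipliers are real with product $1$. By Floquet theory and the stable manifold theorem, a tube around the X-line is covered by coordinates $(\theta,x)$, with $\theta\in\mathbb R$ and $x=(x_1,x_2)$ small, in which
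$$\mathcal D=(1+O(|x|))\,\partial_\theta+(-\mu x_1+O(|x|^2))\,\partial_1+(\mu+O(|x|))\,x_2\partial_2,\qquad\mu>0.\tag{35}$$
The X-line is $\{x=0\}$ and its stable manifold is $\{x_2=0\}$. All coefficients are smooth and periodic in $\theta$. We choose the sections $\theta=\mathrm{const}$ orthogonal to the X-line.

Let $\mathfrak g\,d\theta\,dx$ be the volume element. Represent a vector field $\xi$ by its components multiplied by $\mathfrak g$, denoted $w=(w^0,w^\perp)$. By (27) and (28), the linearized interior equations are $\mathcal L(w,\pi)=(f,0)$, where $f$ is written in covariant components and
$$\mathcal L(w,\pi)=\begin{pmatrix}Mw_{tt}+\mathcal D^*(c_0\mathcal Dw+c_1w)+c_1^T\mathcal Dw+c_2w+L^*\pi-(0,\nabla_x\pi)\\ \nabla_x\cdot w^\perp+Lw-c_3\pi\end{pmatrix}.\tag{36}$$
The operator $L$ is of first order in $\mathcal D$ and $\partial_\theta$. The system is formally symmetric with respect to $d\theta\,dx$. By (15),
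$$Mw\cdot w=\mathfrak g\rho|\xi|^2,\qquad c_0w\cdot w=\mathfrak g\rho\Big(|\xi|^2-\frac{(H\cdot\xi)^2}{\rho p_\rho+|H|^2}\Big).$$
At $x=0$ both matrices are block diagonal. They have the same $\perp$ block $M_\perp(\theta)$, and $\varkappa(\theta):=(M-c_0)_{00}>0$.

9.2. **A singular Alfvén wave.** We use the ordering of ballooning modes [4], in which the wave number across the field is much larger than the wave number along it. Fix $\Theta>0$, let $\omega\to\infty$, and put $T=\Theta\log\omega$. For $-1\le t\le T$ we seek an approximate solution of $\mathcal LW=0$ of the form
$$W=e^{i\omega(\theta-t)}\int_{\mathbb R^2}e^{ik\cdot x}\,(w,\pi)(t,\theta,k)\,dk.$$
Let $\mathcal S^j$ be the class of symbols $\alpha(t,\theta,k)$ that are supported in
$$|\theta-t|\le1,\qquad1\le\omega^{-2}e^{-\mu\theta}k_1\le2,$$
and satisfy, for all $i,l,l'$,
$$|\partial_{t,\theta}^i\partial_{k_1}^l\partial_{k_2}^{l'}\alpha|\le C\omega^{-j}(\log\omega)^C\,k_1^{-l}\,|k|^{-l'}.\tag{37}$$
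No decay in $k_2$ is required, so $W$ is a distribution which may be singular on the stable manifold. We need two properties of these classes.

(i) On the support, $|k|\ge k_1\ge c\omega^2$. So multiplication of the symbol by $|k|^{-1}$, and multiplication of $W$ by $x_1$ or $x_2$, map $\mathcal S^j$ to $\mathcal S^{j+2}$. The operators $x_1\partial_1$, $x_2\partial_1$ and $x_2\partial_2$ preserve $\mathcal S^j$. The linear part of (35) acts on symbols as
$$\mathcal D_0=\partial_\theta+\mu k_1\partial_{k_1}-\mu k_2\partial_{k_2},$$
and every further Taylor term of (35) maps $\mathcal S^j$ to $\mathcal S^{j+2}$.

(ii) If $\alpha'\in\mathcal S^j$, then $(\partial_t+\mathcal D_0)\alpha=\alpha'$ has the solution
$$\alpha=-\int_0^{T-t}\alpha'(t+\tau,\theta+\tau,e^{\mu\tau}k_1,e^{-\mu\tau}k_2)\,d\tau\in\mathcal S^j.$$
Indeed, the support is preserved and the integration costs a factor $O(\log\omega)$. Each derivative in $k_1$ gives a factor $k_1^{-1}$, and each derivative in $k_2$ gives a factor $C(e^{2\mu\tau}k_1+|k_2|)^{-1}\le C|k|^{-1}$. It is essential here that we integrate backward from $t=T$.

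Call $(w^0,w^\perp,\pi)$ an *amplitude of order $j$* if it lies in $\mathcal S^{j+1}\times\mathcal S^j\times|k|^{-1}\mathcal S^{j-1}$. Call $(f_0,f_\perp,g)$ a *residual of order $j$* if it lies in $\mathcal S^{j-1}\times\mathcal S^{j-1}\times|k|\mathcal S^j$.

Insert an amplitude of order $j$ into (36), and expand the coefficients in $x$. By (i), up to residuals of order $j+1$ the result is
$$\begin{aligned}f_0&=-\omega^2\varkappa\,w^0+i\omega\,c_4\cdot w^\perp,\\ f_\perp&=-i\omega\big(2M_\perp(\partial_t+\mathcal D_0)+M_\perp'+c_5\big)w^\perp-ik\pi,\\ g&=ik\cdot w^\perp.\end{aligned}\tag{38}$$
The coefficients $c_4(\theta)$ and $c_5(\theta)$ come from $c_1-c_1^T$, so $c_5$ is antisymmetric. We have used that the coordinate divergence of $\mathcal D$ vanishes at $x=0$.

For any residual of order $j$, system (38) can be solved by an amplitude of order $j$. Let $\mathbf e(\theta,k)$ be the positive multiple of $(-k_2,k_1)$ with $M_\perp\mathbf e\cdot\mathbf e=1$. The third equation holds for
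$$w^\perp=-igk/|k|^2+\alpha\mathbf e.$$
Take the scalar product of the second equation with $\mathbf e$. This eliminates $\pi$. By the normalization of $\mathbf e$ and the antisymmetry of $c_5$, the terms with $\alpha$ reduce to $-2i\omega(\partial_t+\mathcal D_0)\alpha$. So (ii) gives $\alpha\in\mathcal S^j$. The rest of the second equation is parallel to $k$ and determines $\pi$. Finally, the first equation determines $w^0$.

We start from the solution of the homogeneous system (38) given by $w^\perp=\alpha_0\mathbf e$, with
$$\alpha_0=\chi(\theta-t)\,\chi(2\omega^{-2}e^{-\mu\theta}k_1-3).$$
Here $\chi\ge0$ has small support and $\chi(0)=1$. We then remove the residuals of orders $1,2,\dots$ in turn, stopping at a high order. Finally we multiply $W$ by a cut-off in $x$ equal to $1$ near $0$.

The Taylor remainders and the commutators with the cut-off are smooth functions times high powers of $x$, so they are negligible by (i). All error symbols grow at most like $|k|^2$. Thus, for any given $N$, we can arrange that
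$$|\langle\mathcal LW(t),\Psi\rangle|\le C\omega^{-N}\|\Psi\|_{C^4},\qquad-1\le t\le T,\tag{39}$$
for all smooth $\Psi$. The pairing is bilinear.

9.3. **Proof of Theorem 12.** Let $k_*=\frac32e^{-\mu/2}$. Let $f_\omega\in\mathscr X$ have as its only nonzero covariant component the last one,
$$\chi_1(t,\theta,x)\,e^{-i\omega(\theta-t)-ik_*\omega^2x_1},$$
where $\chi_1\ge0$ is a narrow bump centered at $(-\frac12,-\frac12,0)$. Then $\|f_\omega\|_{C^l}\le C\omega^{2l}$. By Fourier inversion, as $\omega\to\infty$,
$$\int\langle(f_\omega,0),W\rangle\,dt\to(2\pi)^2\iint\chi_1(t,\theta,0)\,\chi(\theta-t)\,\chi(2k_*e^{-\mu\theta}-3)\,\mathbf e^2(\theta,(1,0))\,d\theta\,dt>0.$$

Let $\xi_\omega$ be the corresponding solution. Green's formula expresses the left side as a term at $t=T$, plus the time integral of the pairing of $\mathcal LW$ with the unknowns $(w,\pi)$ of $\xi_\omega$. By (34), $\|\xi_\omega(t)\|_{C^5}$ is bounded on $[-1,T]$ by a power of $\omega$ that does not depend on $N$. So the integral tends to zero, by (39), if $N$ is large.

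At $t=T$ the symbols are supported in $|k|\ge k_T:=c\omega^2e^{\mu T}$. In two dimensions, $\int_{|k|\ge k_T}|\hat\Psi|\,dk\le Ck_T^{-2}\|\Psi\|_{H^3}$. So the term at $t=T$ is at most $Ce^{-2\mu T}\|\boldsymbol\xi_\omega(T)\|_{C^3}$. Therefore, for each $\Theta$ and all large $\omega$,
$$\|\boldsymbol\xi_\omega(T)\|_{C^3}\ge c\,e^{2\mu T},\qquad T=\Theta\log\omega.\tag{40}$$

If the theorem failed for this $\mu$, the Banach-Steinhaus theorem would give $l$ such that $\|\boldsymbol\xi(t)\|_{C^3}\le Ce^{\mu t}\|f\|_{C^l}$ for all $f\in\mathscr X$. This contradicts (40) when $\mu\Theta>2l$. $\square$

## 10. Proof of the nonlinear instability

By Lemma 7, $\delta W$ is a closed semibounded form with domain $V$ in $L^2(\rho\,dx)$. Let $\mathcal W$ be its self-adjoint operator, and define $\Lambda\ge0$ by $\Lambda^2=\max(0,-\inf\operatorname{spec}\mathcal W)$.

10.1. **Comparison with the linear solution.** Fix $f\in\mathscr X$ and its solution $\xi$. Apply Lemma 11 with $t_0=-1$, $T=0$, $u^a=\delta\xi$ and $F^a=(\delta f,0)$. By (13), $\mathcal F(0)=O(\delta^2)$. So for small $\delta$ the problem $\mathbb F(u)=(\delta f,0)$ has a unique smooth solution $u^\delta$ vanishing in the past. On $[-1,0]$ it equals $\delta\xi+O(\delta^{3/2})$ in every $C^l$. In particular, the data $\mathbf u^\delta(0)$ are compatible and of size $O(\delta)$ in every $C^l$.

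Continue $u^\delta$ to $t>0$ by Theorem 4. The solution exists at least until the first time $T_\delta\le\infty$ at which $\|\mathbf u^\delta\|_{C^{r_*}}=\epsilon_*$.

We now use a bootstrap of the kind found in [5]. The difference $u^\delta-\delta\xi$ solves the linear problem at $u=0$, with the quadratic remainder $(f_1,g_1)$ of $\mathbb F$ as data. By Schauder estimates for (8) and interpolation, for $t\le T_\delta$,
$$\|f_1(t)\|_{L^2}+\|\partial_tg_1(t)\|_{L^2(\Gamma)}\le C\|\mathbf u^\delta(t)\|_{C^2}^2\le C\|\mathbf u^\delta(t)\|_{L^2}^{3/2}.$$
For any $\gamma>\Lambda$, Lemma 8 therefore gives
$$\|(\mathbf u^\delta-\delta\boldsymbol\xi)(t)\|^2_{L^2}\le C_\gamma\int_{-1}^te^{2\gamma(t-\tau)}\|\mathbf u^\delta(\tau)\|_{L^2}^3\,d\tau.$$
Let $\lambda>2\gamma/3$ and $T\le T_\delta$. Suppose that $\delta\|\boldsymbol\xi(t)\|_{L^2}\le\alpha e^{\lambda(t-T)}$ for $t\le T$, with $\alpha$ small. A continuity argument shows that $\|\mathbf u^\delta(t)\|_{L^2}\le2\alpha e^{\lambda(t-T)}$, and hence
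$$\|(\mathbf u^\delta-\delta\boldsymbol\xi)(T)\|_{L^2}\le C\alpha^{3/2}.\tag{41}$$
Neither $C$ nor the required smallness of $\alpha$ depends on $T$ or $\delta$.

10.2. **The case $\Lambda>0$.** Take $\lambda=\frac34\Lambda$ and $\Lambda<\gamma<\frac98\Lambda$. Choose a smooth $f_0$ whose spectral projection on $[-\Lambda^2,-\frac34\Lambda^2]$ is nonzero. Let $f=\chi(t)\rho f_0$, with a bump function $\chi\ge0$. By Duhamel's formula and the spectral theorem, $e^{-\lambda t}\|\boldsymbol\xi(t)\|_{L^2}\to\infty$. So there are times $t_n\to\infty$ at which this function is at least $1$ and at least as large as at all earlier times.

Fix a small $\alpha$ and put $\delta_n=\alpha/\|\boldsymbol\xi(t_n)\|_{L^2}$. Then $t_n\le\lambda^{-1}\log(1/\delta_n)$. Either $T_{\delta_n}\le t_n$, or (41) gives $\|\mathbf u^{\delta_n}(t_n)\|_{L^2}\ge\alpha/2$. In both cases the conclusion of (b) holds, with $T_n=\min(t_n,T_{\delta_n})$.

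10.3. **The case $\Lambda=0$ with an X-line.** Take $f$ from Theorem 12, and choose $t_n\to\infty$ with $\|\boldsymbol\xi(t_n)\|_{C^3}\ge e^{\mu t_n}$. Put $\bar\delta_n=e^{-\mu t_n/2}$. We claim that for every large $n$ there is $\delta_n\le\bar\delta_n$ with $T_{\delta_n}\le t_n$. This gives (b), since $t_n\le(2/\mu)\log(1/\delta_n)$.

Suppose instead that $T_\delta>t_n$ for all $\delta\le\bar\delta_n$. Take $\lambda=\gamma=\mu/18$. By Lemma 8, $\|\boldsymbol\xi(t)\|_{L^2}\le Ce^{\gamma t}$. So (41) applies with $\alpha=C\delta e^{\gamma t_n}\le C\delta^{8/9}$. The functions $\mathbf v_\delta=\delta^{-1}\mathbf u^\delta(t_n)$ then satisfy
$$\|\mathbf v_\delta-\boldsymbol\xi(t_n)\|_{L^2}\le C\delta^{1/3},\qquad\|\mathbf v_\delta\|_{H^{r_*}}\le C\delta^{-1}.$$
Interpolation gives $\|\mathbf v_\delta-\mathbf v_{\delta/2}\|_{H^5}\le C\delta^{(1-20/r_*)/3}$. The exponent is positive because $r_*\ge21$. Summing over $\delta=2^{-i}\bar\delta_n$, $i\ge0$, we get
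$$e^{\mu t_n}\le C\|\boldsymbol\xi(t_n)\|_{H^5}\le C\bar\delta_n^{-1}=Ce^{\mu t_n/2}.$$
This is false for large $n$. The proof of Theorem 2 is complete. $\square$

## Appendix A. Proof of Lemma 1

By a partition of unity we may work in the half-space $x_1>0$, with the conormal fields $x_1\partial_1,\partial_2,\partial_3$. Take a Schwartz function $\varrho$ supported in $[0,\infty)$, with integral $1$ and all higher moments zero (cf. [20, Ch. VI]). Define
$$S_\theta u=\int u\big(t-\sigma_0\theta^{-1/8},\,X_1,\,x_2+\sigma_2\theta^{-1/4},\,x_3+\sigma_3\theta^{-1/4}\big)\prod_{i=0}^4\varrho(\sigma_i)\,d\sigma,$$
where $X_1=(1+\sigma_1\theta^{-1/4})x_1+\sigma_4\theta^{-1}$. For each $\sigma$, this substitution uses only earlier times and does not increase any of the base norms. On the composed function we have
$$\partial_t=-\theta^{1/8}\partial_{\sigma_0},\quad x_1\partial_1=(\theta^{1/4}+\sigma_1)\partial_{\sigma_1},\quad\partial_{2,3}=\theta^{1/4}\partial_{\sigma_{2,3}},\quad\partial_1=\theta(1+\sigma_1\theta^{-1/4})\partial_{\sigma_4}.$$
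Also $\theta\partial_\theta=-\sum w_i\sigma_i\partial_{\sigma_i}$, where $(w_i)=(\frac18,\frac14,\frac14,\frac14,1)$.

Let $\operatorname{wt}Y\le a$. Integrating by parts, we write $\theta^{1-a}Y\partial_\theta S_\theta u$ as a finite sum of integrals of the same type, with bounded factors and Schwartz product kernels. In each kernel, the factor in one variable $\sigma_i$ has all its moments equal to zero. It is therefore the derivative of order $s/w_i$ of a Schwartz function supported in $[0,\infty)$. Move these derivatives back onto $u$, using $x_1\le X_1$ when $i=1$. This gives, for all $s\in\mathbb N$,
$$\|Y\partial_\theta S_\theta u\|\le C\theta^{a-s-1}\|u\|_s,\qquad\|YS_1u\|\le C\|u\|_0.$$
Integration in $\theta$ gives (10). For (11), take $a=(1-\vartheta)r+\vartheta s$ and integrate $\theta^{a-1}\min(\theta^{-r}\|u\|_r,\theta^{-s}\|u\|_s)$ over $\theta\ge1$. For the tangential norms omit $\sigma_4$. On $\Gamma$ omit also $\sigma_1$. $\square$

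## Appendix B. The flow of the magnetic field

**Lemma 13.** *Let $B\ne0$ in $\overline{\Omega^+}$. If there is no X-line in $\overline{\Omega^+}$, then (21) holds. If $B$ has nested magnetic surfaces, then each $\|\phi_\tau\|_{C^j}$ grows at most polynomially in $|\tau|$.*

We use two known results.

1. For a smooth flow on a compact invariant set, the limit of $\tau^{-1}\log\max|\nabla\phi_\tau|$ as $\tau\to+\infty$ is the supremum of the largest Lyapunov exponents of the ergodic invariant probability measures [16].
2. Let a smooth flow on a closed manifold have an ergodic invariant probability measure whose support contains no zero of the vector field. Assume that all its Lyapunov exponents, except the one along the flow, are nonzero. Then its support lies in the closure of the union of the hyperbolic closed orbits. This is Katok's theorem [9] in its version for flows; see [11].

*Proof.* By variation of constants and induction, it suffices to treat $j=1$.

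Suppose that (21) fails. By the first result, applied to $B$ or $-B$, some ergodic measure has a nonzero exponent. The exponent along $B$ is zero and the flow preserves volume, so the exponents are $\mu,0,-\mu$ with $\mu>0$.

If the measure is carried by $\Omega^+$, extend $B$ to a closed manifold. The second result gives a hyperbolic closed orbit that meets $\Omega^+$, and hence lies in it. If the measure is carried by $\Gamma$, apply the second result to the flow on $\Gamma$. We get a closed orbit with a multiplier of modulus different from one. Its two multipliers have product $1$, so it is an X-line. This proves the first assertion.

Now let the surfaces be nested. Near a critical line, $|\nabla\psi|^2$ is comparable to the distance of $\psi$ from its critical value. So along every other field line, $|\nabla\psi|$ varies by a uniformly bounded factor.

The map $\nabla\phi_\tau$ preserves $B$, $d\psi$ and volume. In the orthonormal frame whose first vector is $B/|B|$ and whose third is $\nabla\psi/|\nabla\psi|$, it is therefore triangular, with diagonal entries bounded uniformly in $\tau$. Write $\nabla\phi_{\pm n}$ as a product of $n$ bounded triangular matrices. Each entry is a sum of $O(n^2)$ terms, and each term is a product of at most two off-diagonal entries and three bounded diagonal products. Hence $|\nabla\phi_\tau|\le C(1+|\tau|)^2$. By continuity this holds on the critical lines too. $\square$
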